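\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cH}{\mathcal H}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\sP}{\mathsf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bg}{\check g}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Crofton Measures on Divisible Convex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Busemann's approach to Hilbert's fourth problem builds a metric with straight geodesics out of a measure on hyperplanes. Let $\Gamma$ divide a strictly convex domain $\Omega\subset\RP^n$. For $n=2$ the $\Gamma$-invariant measures on hyperplanes are the geodesic currents. We classify them for $n\geq3$: unless $\Omega$ is an ellipsoid, they are all purely atomic. This extends a case of Ratner's measure classification to convex projective manifolds.

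It follows that for $n\ge3$ hyperbolic geometry is the only $\Gamma$-invariant solution of Hilbert's problem that Busemann's construction produces, even if signed measures are allowed.
\end{abstract}

\maketitle

\section{Introduction}

A discrete group $\Gamma$ of projective transformations \emph{divides} a properly convex domain $\Omega\subset\RP^n$ if it preserves $\Omega$ and acts cocompactly on it. Such a group also acts on the space $\cH$ of projective hyperplanes that meet $\Omega$. We determine the invariant Radon measures of this action when $\Omega$ is strictly convex and $n\geq3$.

The answer was known in two cases, and the two look very different. For $n=2$ the invariant measures are Bonahon's geodesic currents \cite{Bon}. They form an infinite-dimensional cone with many nonatomic elements. For $n\geq3$ and $\Omega$ an ellipsoid, $\cH$ is a homogeneous space of ${\rm PO}(n,1)$, and Ratner's theorem \cite{Rat} leaves only the Liouville measure and measures on discrete orbits. Other strictly convex divisible domains exist in every dimension (see \cite{BenI,Kap}). Their projective automorphism groups are discrete, so Ratner's theorem does not apply. As far as we know, the classification was open for each of them with $n\ge3$.

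Part of the interest of the question comes from Hilbert's fourth problem, which asks for the metrics on a convex domain for which segments are geodesics. A signed Radon measure $m$ on $\cH$ is a \emph{Crofton measure} for a metric $d'$ on $\Omega$ if
\[
d'(p,q)=m\{H\in\cH: H\cap[p,q]\neq\emptyset\}\qquad\text{for all }p,q\in\Omega .
\]
Busemann proposed this formula as a source of solutions \cite{Bus}. In the plane it gives all continuous solutions \cite{Ale,Amb,Pog}, and in higher dimension it gives all smooth ones \cite{Pog,Sza}. In particular, the Hilbert metric of every planar domain has a Crofton measure. We show that in higher dimension a cocompact group rules out all of these solutions but one.

\begin{theorem}\label{thm-crofton}
Let $\Gamma$ divide a strictly convex domain $\Omega\subset\RP^n$, with $n\geq3$. The following are equivalent:
\begin{enumerate}
\item $\Omega$ is an ellipsoid,
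\item The Hilbert metric of $\Omega$ has a Crofton measure,
\item Some $\Gamma$-invariant metric on $\Omega$ has a Crofton measure,
\item There is a nonzero $\Gamma$-invariant Radon measure on $\cH$ without atoms.
\end{enumerate}
Any metric as in {\rm(3)} is a multiple of the hyperbolic metric.
\end{theorem}

Call $H\in\cH$ \emph{closed} if its stabilizer in $\Gamma$ acts cocompactly on $H\cap\Omega$. The counting measure $m_H$ of the orbit of a closed hyperplane is an invariant Radon measure. When $\Omega$ is an ellipsoid there is also the ${\rm PO}(n,1)$-invariant Liouville measure $m_0$. Theorem \ref{thm-crofton} comes from the fact that nothing else occurs.

\begin{theorem}\label{thm-classification}
Let $\Gamma$ divide a strictly convex domain $\Omega\subset\RP^n$, with $n\geq3$. Every $\Gamma$-invariant signed Radon measure on $\cH$ has the form
\[
c_0m_0+\sum_i c_i\,m_{H_i},
\]
where the $H_i$ are closed hyperplanes and the first term is absent unless $\Omega$ is an ellipsoid.
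\end{theorem}

\subsubsection{The Exterior of the Domain}
By duality, Theorem \ref{thm-classification} also describes the action of $\Gamma$ outside $\Omega$.

\begin{corollary}\label{cor-exterior}
If $\Omega$ is as above and is not an ellipsoid, then every $\Gamma$-invariant Radon measure on $\RP^n-\overline\Omega$ is purely atomic.
\end{corollary}

Our results have three limits. We assume strict convexity. We do not treat subspaces of codimension greater than one. Finally, we do not classify the invariant solutions of Hilbert's problem that have no Crofton measure. By Theorem \ref{thm-crofton}, the Hilbert metric is such a solution whenever $\Omega$ is not an ellipsoid.

\subsection{Outline of Proof of Theorem \ref{thm-classification}}
The last step is modeled on the end of Nolte's proof that the leaves of a non-Fuchsian properly convex foliated projective structure are not all projectively equivalent \cite{Nol}. Nolte first upgrades a family of equivalences between leaves, of which no regularity is known, to a continuous family. Sliding along this family to the fixed points of a group element gives an identity between its eigenvalues. Benoist's limit cone theorem then shows that no Zariski dense group satisfies the identity.

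Our leaves are the sections $H\cap\Omega$, and the irregular object is a nonatomic invariant measure $m$. We show that $m$ has a continuous positive density. Evaluating the density at the hyperplanes fixed by a group element forces its middle eigenvalues to have modulus $1$, and the limit cone theorem finishes the proof.

The upgrade is the difficult step. It uses Lusin's theorem and a drift argument, which we call sliding. We run a random walk along each leaf, which is reversible because $m$ is invariant. Since $m$ has no atoms, there are two typical leaves that are very close. We follow both into the past until they have separated by a controlled amount, and then move forward in a new direction. Seen from there, the two leaves belong to a pencil of hyperplanes whose sections are tangent at a point of $\partial\Omega$. Comparing their statistics bounds the derivative of $m$ along such pencils. The pencils point in all directions, so $m$ has a continuous density.

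\subsection{Context and Related Results}

\subsubsection{Divisible Domains}
The closest earlier result is Benoist's theorem that the geodesic flow of $\Omega/\Gamma$ preserves no density unless $\Omega$ is an ellipsoid \cite{BenI}. Its proof also ends with a constraint on eigenvalues. It says nothing about singular measures, which are the main concern here and which do occur for $n=2$.

Dey, Douba and Tsouvalas \cite{DDT} recently asked about the topological dynamics of $\Gamma$ on $\RP^n-\overline\Omega$. They obtained answers when $\Gamma$ meets a conjugate of ${\rm SO}_\circ(n,1)$ in a Zariski dense subgroup. Corollary \ref{cor-exterior} settles the corresponding question about invariant measures, with no such hypothesis.

\subsubsection{Periodic Solutions of Hilbert's Problem}
\'Alvarez Paiva and Barbosa Gomes \cite{AG} determined the $C^2$ Finsler metrics with straight geodesics on compact Euclidean space forms. Theorem \ref{thm-crofton} is a counterpart in negative curvature. It replaces smoothness with the existence of a Crofton measure.

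\subsubsection{Measure Rigidity}
The comparison of two nearby typical points goes back to Ratner \cite{Rat}. Our version, in which one goes back in time and chooses a new future, is modeled on the exponential drift of Benoist and Quint \cite{BQ} and its development by Eskin and Mirzakhani \cite{EM}. See \cite{BEFR} for smooth dynamics, and \cite{FFL} for Ratner-type phenomena for hypersurfaces in analytic manifolds of negative curvature. We use no theorem from these works.

\medskip
\noindent\textbf{Organization.} Background on divisible domains is in \S\ref{sec-domains}, and the random walk is constructed in \S\ref{sec-walk}. The theorems are proved in \S\ref{sec-proofs}. Three auxiliary lemmas are proved in the appendix.

\section{Strictly Convex Divisible Domains}\label{sec-domains}

From now on $\Gamma$ divides a strictly convex domain $\Omega\subset\mathbb P(V)$, where $V=\R^{n+1}$ is Euclidean and $n\geq3$. We lift $\Gamma$ to a group of linear maps of determinant $\pm1$ that preserves a convex cone over $\Omega$. For $z\in\overline\Omega$, let $\hat z$ be its unit lift to the closed cone.

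Let $d$ be the Hilbert metric and fix $o\in\Omega$. Write $|g|=d(o,go)$, write $B(r)$ for the closed ball of radius $r$ about $o$, and write $(z|z')$ for the Gromov product at $o$. Fix $r_0$ with $\Gamma B(r_0)=\Omega$. The letters $c$ and $C$ denote positive constants that may change from line to line. By the \v Svarc--Milnor lemma, $\|g\|\le Ce^{C|g|}$ and $\#\{g:|g|\le t\}\le Ce^{Ct}$.

\subsection{Results of Benoist}
Let $\sigma_1\ge\dots\ge\sigma_{n+1}$ denote singular values.

\begin{theorem}\label{thm-benoist}
With $\Omega$ and $\Gamma$ as above:
\begin{enumerate}
\item The boundary $\partial\Omega$ is $C^1$, the metric $d$ is Gromov hyperbolic, and $\overline\Omega$ is its Gromov compactification. The dual domain is strictly convex and is divided by $\Gamma$ \cite{BenI}.
\item $\sigma_1(g)/\sigma_2(g)\geq ce^{c|g|}$ for all $g\in\Gamma$.
\item If $\Omega$ is not an ellipsoid, then $\Gamma\cap{\rm SL}(V)$ is Zariski dense in ${\rm SL}(V)$ \cite{BenCones}.
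\end{enumerate}
\end{theorem}

Part (2) says that $\Gamma$ is projective Anosov. It follows from \cite{BenI}; see \cite{GW,BPS}.

Let $\ell_1(g)\geq\dots\geq\ell_{n+1}(g)$ be the logarithms of the moduli of the eigenvalues of $g$.

\begin{theorem}[Benoist \cite{BenLim}]\label{thm-cone}
If $\Gamma'<{\rm SL}(V)$ is Zariski dense, then the smallest closed cone containing the vectors $(\ell_i(g))_i$, $g\in\Gamma'$, has nonempty interior in $\{\sum\ell_i=0\}$.
\end{theorem}

\subsection{Covectors}
For $h\in V^*$ write $hg=h\circ g$, and put $h\cdot g=hg/\|hg\|$. For $y\in\partial\Omega$, let $\eta_y$ be the unit covector that is positive on the cone and vanishes at $y$.

\begin{lemma}[Growth of Covectors]\label{lem-growth}
Let $g\in\Gamma$ and $y,y'\in\partial\Omega$.
\begin{enumerate}
\item If $\ker(hg)$ meets $B(r_0+2)$, then $\|hg\|\leq Ce^{-c|g|}\|h\|\|g\|$.
\item $\|\eta_yg\|\geq ce^{-C(y|go)}\|g\|$.
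\item There is a line in $V^*$, depending only on $g$, whose distance from any covector $\psi$ is at most $Ce^{-c|g|}\|\psi g\|\|g^{-1}\|$.
\item $\|\eta_y-\eta_{y'}\|\leq Ce^{-c(y|y')}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $z\in B(r_0+2)$ and $\|v\|\le c$, then $\hat z\pm v$ lie in the cone, and so do $g\hat z\pm gv$. As the closed cone contains no line, this gives
\begin{equation}\label{eq-norm}
\|g\hat z\|\geq c\|g\|\qquad (z\in B(r_0+2)).
\end{equation}

(1) We may assume $|g|$ is large. Write $g=\sigma_1\,e\otimes v+g'$, with $e\in V$ and $v\in V^*$ of norm one and $\|g'\|=\sigma_2$. Take $z\in B(r_0+2)$ with $h(g\hat z)=0$. By \eqref{eq-norm}, $|v(\hat z)|\geq c$. Thus $\sigma_1|h(e)|\leq C\sigma_2\|h\|$, and so $\|hg\|\leq C\sigma_2\|h\|$.

(2) By strict convexity and compactness, $\eta_y(\hat z)$ is bounded below when $(y|z)$ is bounded. For general $z\in\Omega$, choose $\gamma\in\Gamma$ with $\gamma o$ within $r_0$ of the point of $[o,y)$ at distance $(y|z)$ from $o$. Then $(\gamma^{-1}y|\gamma^{-1}z)\le C$, so
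\[
\eta_y(\hat z)\geq c\|\eta_y\gamma\|\|\gamma^{-1}\hat z\|\geq c\|\gamma\|^{-1}\|\gamma^{-1}\|^{-1}\geq ce^{-C(y|z)}.
\]
Take $z=go$ and use \eqref{eq-norm}.

(3) The distance from $\psi$ to the most contracted singular line is at most $\|\psi g\|/\sigma_n(g)$. Apply Theorem \ref{thm-benoist}(2) to $g^{-1}$.

(4) Choose $g$ with $go$ within $r_0$ of the point of $[o,y)$ at distance $(y|y')$ from $o$. Then $(g^{-1}y|g^{-1}o)\le C$. Part (2), applied to $g^{-1}y$ and $g^{-1}$, gives $\|\eta_yg\|\|g^{-1}\|\leq C$. The same holds for $y'$. By (3), both covectors are within $Ce^{-c|g|}$ of one line, and both are at least $c$ on $\hat o$.
\end{proof}

\section{Random Walks Along Hyperplanes}\label{sec-walk}

\subsection{Closed Hyperplanes}

\begin{lemma}[Atoms]\label{lem-atoms}
A hyperplane $H\in\cH$ is closed if and only if its orbit is locally finite in $\cH$.
\end{lemma}

\begin{proof}
Let $\Gamma_H$ be the stabilizer. The translates of $H$ that meet $B(r)$ correspond to the cosets $\Gamma_Hg$ with $d(go,H\cap\Omega)\leq r$. If there are finitely many for $r=r_0$, then $H\cap\Omega$ is covered by the $\Gamma_H$-translates of finitely many balls. Conversely, if $H$ is closed, then these cosets have representatives with $|g|$ bounded. Finally, the hyperplanes in a compact subset of $\cH$ all meet some ball $B(r)$.
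\end{proof}

\subsection{The Walk}
Fix a smooth even function $a$ from the unit sphere of $V^*$ to $[0,1]$. We require that $a(h)=1$ if $\ker h$ meets $B(r_0+1)$, and that $a(h)=0$ if $\ker h$ misses $B(r_0+2)$. Functions on the sphere are extended to $V^*-\{0\}$ to be homogeneous of degree zero. Put
\[
S=\{s\in\Gamma:|s|\leq2r_0+2\},\qquad Z(h)=\sum_{s\in S}a(hs).
\]
If $a(h)>0$ then $1\leq Z(h)\leq\#S$. Choose a smooth function $\widetilde Z\geq\max(Z,1/2)$ that equals $Z$ where $Z\geq1$, and set
\[
p(h,s)=a(hs)/\widetilde Z(h).
\]
The \emph{walk from $h$} is the sequence $g_0=e$, $g_k=s_1\cdots s_k$, where $s_{k+1}=s$ with probability $p(hg_k,s)$. Its law is denoted $\PP_h$. If $a(h)>0$, the walk is defined for all time, and $g_ko$ stays within $r_0+2$ of $\ker h$. If $a(h)=0$, the walk either dies at once or enters $\{a>0\}$.

Suppose $a(h)>0$ and $x\in\partial\Omega\cap\ker h$. Take a ray from a point of $B(r_0+2)\cap\ker h$ to $x$. Choose $g_1,g_2,\dots$ with $g_jo$ within $r_0$ of the point at distance $j-1$ along the ray. We call this a \emph{guided path} to $x$. Since $a(hg_j)=1$, the walk follows its first $j$ steps with probability at least $(\#S)^{-j}$. So does the walk from any $h'$ with $a(h')>0$ that is close enough to $h$ in terms of $j$.

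The next lemma collects estimates of a standard kind. We need them uniformly in $h$, so we prove them in the appendix. They fail for $n=2$.

\begin{lemma}[Escape]\label{lem-escape}
Let $a(h)>0$ and $z\in\overline\Omega$. With constants independent of $h$ and $z$:
\begin{enumerate}
\item $\PP_h(|g_k|\leq ck)\leq Ce^{-ck}$.
\item Almost surely $g_ko$ tends to a point $y\in\partial\Omega\cap\ker h$, and $\PP_h((y|g_ko)\leq ck)\leq Ce^{-ck}$.
\item $\PP_h(\sup_k(z|g_ko)\geq L)\leq Ce^{-cL}$ and $\PP_h((z|y)\geq L)\leq Ce^{-cL}$.
\item The law of the \emph{exit point} $y$ has no atoms, and its support is $\partial\Omega\cap\ker h$.
\end{enumerate}
\end{lemma}

Since $p$ is Lipschitz, the walks from $h$ and $h'$ can be coupled step by step. If they have agreed for $k$ steps, they then disagree at the next with probability at most $C\|h\cdot g_k-h'\cdot g_k\|$. We always use this coupling. By Lemmas \ref{lem-escape}(2) and \ref{lem-growth}(4), outside an event of probability $Ce^{-cN}$, two walks that agree for $N$ steps have exit points satisfying
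\begin{equation}\label{eq-exit}
\|\eta_y-\eta_{y'}\|\leq Ce^{-cN}.
\end{equation}
Finally, we fix $\Lambda>1$ large in terms of $S$. It will bound the factor by which norms and distances change in one step.

\section{Proofs of the Main Theorems}\label{sec-proofs}

Until \S\ref{sec-deduction}, $m$ is a nonzero $\Gamma$-invariant positive Radon measure on $\cH$ without atoms. We lift it to the unit sphere of $V^*$. The tools are set up in \S\S\ref{sec-notation}--\ref{sec-past} and the sliding argument is in \S\ref{sec-sliding}. We obtain a continuous density in \S\ref{sec-density} and apply the limit cone theorem in \S\ref{sec-cone}.

\subsection{Notation, Conventions, and Definitions}\label{sec-notation}
A \emph{state} is a pair $\xi=(h,\eta)$, taken up to a common positive factor, where $h\in V^*-\{0\}$ and $\eta$ is a positive multiple of some $\eta_y$. Its \emph{level} is $w(\xi)=\log(\|\eta\|/\|h\|)$. Put
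\[
\xi g=(hg,\eta g),\qquad v_t\xi=(h+t\eta,\eta),
\]
and let $D$ denote the derivative along $v_t$ at $t=0$. The maps $v_t$ commute with $\Gamma$, and hence so does $D$. They move $\ker h$ in the pencils mentioned in the introduction.

The walk from $h$ moves a state through $\xi_k=\xi g_k$. Write $w_k=w(\xi_k)$. These levels have bounded increments. Lemma \ref{lem-growth}(1) and (2) give $w_k-w_0\geq c|g_k|-C(y|g_ko)-C$, where $y$ is the zero of $\eta$. So by Lemma \ref{lem-escape}, $\PP_h(w_k-w_0\leq ck)\leq Ce^{-ck}$ when $a(h)>0$. Thus $w_k\to\infty$. By the strong Markov property, the expected number of visits of $w_k$ to any unit interval is bounded, whatever the initial state.

Call a Borel function $\varphi$ on states \emph{admissible} if $|\varphi|\leq Ce^w\mathbf 1_{w\leq C}$ for some $C$. For such a function we have just shown that
\begin{equation}\label{eq-green}
\sup_\xi\ \EE_\xi\sum_{k\geq0}|\varphi(\xi_k)|<\infty .
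\end{equation}
Fix a smooth function $\theta:\R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Set
\[
q(\xi,s)=\theta(w(\xi))\,p(h,s),\qquad \sP\varphi(\xi)=\sum_sq(\xi,s)\varphi(\xi s),\qquad G=\sum_{k\geq0}\sP^k.
\]
So $\sP$ describes the walk killed at positive levels, and $G\varphi$ is bounded when $\varphi$ is admissible. The functions $Dq(\cdot,s)$ and $D^2q(\cdot,s)$ are admissible. We write $D^j\sP$ for the operator with coefficients $D^jq$.

Our test functions are
\begin{equation}\label{eq-test}
f(\xi)=F(h)\,\chi(w)\,\eta(z)/\|\eta\|,
\end{equation}
where $F$ is smooth on the sphere, $\chi\in C^\infty_c(\R)$, and $z\in V$. Put $u=Gf$. In \S\S\ref{sec-potentials}--\ref{sec-sliding}, constants may depend on $f$.

\subsection{Potentials}\label{sec-potentials}

\begin{lemma}[Regularity of Potentials]\label{lem-potential}
The function $u$ has the following properties.
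\begin{enumerate}
\item $Du=G\varphi_f$, where $\varphi_f=Df+(D\sP)u$ is admissible.
\item $|u(v_t\xi)-u(\xi)-tDu(\xi)|\leq C_ut^2$ whenever $|t|e^{w(\xi)}<1$.
\item Let $\xi=(h,\eta)$ have $a(h)>0$ and $w(\xi)\leq0$. If $\xi'=(h',\eta')$ and $\|h'-h\|+\|\eta'-\eta\|\leq\kappa\|\eta\|$, then $|u(\xi')-u(\xi)|\leq C\kappa^c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u_0=0$ and $u_N=f+\sP u_{N-1}$. Then
\begin{align*}
Du_N&=Df+(D\sP)u_{N-1}+\sP Du_{N-1},\\
D^2u_N&=D^2f+(D^2\sP)u_{N-1}+2(D\sP)Du_{N-1}+\sP D^2u_{N-1}.
\end{align*}
So \eqref{eq-green} bounds $u_N$, then $Du_N$, then $D^2u_N$, uniformly in $N$. Letting $N\to\infty$ gives (2) and the equation $Du=\varphi_f+\sP Du$. Since $Du$ is bounded and the walk is almost surely killed, $\sP^kDu\to0$. This gives (1).

For (3) we may assume that $\kappa$ is small. Run the killed walk from $\xi$ and put $\xi'_k=\xi'g_k$. Let $\tau$ be the first time that $\|\eta g_k\|<\sqrt\kappa\,\|\eta\|\|g_k\|$. By Lemmas \ref{lem-growth}(2) and \ref{lem-escape}(3), $\tau$ is finite with probability at most $C\kappa^c$. For $k<\tau$,
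\[
\|h'g_k-hg_k\|+\|\eta'g_k-\eta g_k\|\leq\sqrt\kappa\,\|\eta g_k\|.
\]
The level is bounded above while the walk is alive. So for $k<\tau$, the values of $f$ and of $q(\cdot,s)$ at $\xi_k$ and $\xi_k'$ differ by at most $C\sqrt\kappa\,e^{w_k}$. Now iterate the identity
\[
u(\xi')-u(\xi)=f(\xi')-f(\xi)+\sum_s\big(q(\xi',s)-q(\xi,s)\big)u(\xi's)+\sum_sq(\xi,s)\big(u(\xi's)-u(\xi s)\big)
\]
up to time $\tau$. By \eqref{eq-green}, the result is at most $C\sqrt\kappa+C\kappa^c$ in absolute value.
\end{proof}

\subsection{The Remote Past}\label{sec-past}
Scale $m$ so that $\pi=aZm$ is a probability measure. Since $m$ is invariant, the measure $p(h,s)\,d\pi(h)=a(h)a(hs)\,dm(h)$ is preserved by $(h,s)\mapsto(h\cdot s,s^{-1})$. So the walk is reversible. The two-sided stationary process $(h_k,s_k)_{k\in\mathbb Z}$, with $h_k=h_{k-1}\cdot s_k$, can therefore be described as follows. Choose $h_0$ according to $\pi$. Then take two independent walks from $h_0$: a forward walk $g_k=s_1\cdots s_k$ and a \emph{backward walk} $\bg_k=s_0^{-1}\cdots s_{1-k}^{-1}$.

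Let $y$ be the exit point of the backward walk. Choose $w_0\in\R$ according to Lebesgue measure, and put
\[
\xi_0=(h_0,e^{w_0}\eta_y),\qquad \xi_k=\xi_0g_k,\qquad \xi_{-k}=\xi_0\bg_k\qquad(k\geq0).
\]
This defines a $\sigma$-finite measure $\bQ$ on two-sided paths. It is invariant under the shift, because the shift translates $w_0$ by a function of the other coordinates. Given the path up to time $0$, the rest is the walk from $\xi_0$.

\subsubsection{Backward Estimates}
Put
\[
E_k=\|h_0\bg_k\|\|\bg_k^{-1}\|,\qquad J_k=\|\eta_y\bg_k\|\|\bg_k^{-1}\|\geq1,\qquad\text{so that}\qquad e^{w_{-k}-w_0}=J_k/E_k .
\]
We apply Lemma \ref{lem-growth}(1) and (2) to $\bg_k^{-1}$. The first gives $E_k\geq ce^{c|\bg_k|}$, and the second bounds $\log J_k$ by $C(\bg_k^{-1}y|\bg_k^{-1}o)+C$. Let $\mathcal F_k$ be generated by $h_0$ and the first $k$ backward steps. Given $\mathcal F_k$, the point $\bg_k^{-1}y$ is the exit point of the walk from $h_{-k}$. So Lemma \ref{lem-escape}(3) gives
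\begin{equation}\label{eq-J}
\PP(J_T\geq t\mid\mathcal F_T)\leq Ct^{-c}\qquad\text{for every finite stopping time }T.
\end{equation}
Consequently, for every $h_0$ with $a(h_0)>0$,
\begin{equation}\label{eq-back}
\EE\big[\min(1,e^{w_{-k}-w_0})\mid\mathcal F_k\big]\leq Ce^{-c|\bg_k|},\qquad \PP_{h_0}(w_{-k}-w_0\geq-ck)\leq Ce^{-ck}.
\end{equation}

\subsubsection{Limits}
Almost every path has $w_k\to\pm\infty$ as $k\to\pm\infty$. So the first time $\tau_\ell$ at which $w_k>\ell$ is well defined, and $\{\tau_\ell=0\}$ is a fundamental domain for the shift. The restriction of $\bQ$ to it is finite, and gives a measure $Q$ on paths modulo the shift that does not depend on $\ell$. The event $\{\tau_\ell=0\}$ depends only on the past. So under $Q$, given the path up to $\tau_\ell$, the rest is the walk from $\xi_{\tau_\ell}$.

Put $\Theta_k=\prod_{j<k}\theta(w_j)$. Say that $g$ is \emph{$L$-accessible} from $h$ if $\PP_h(g_j=g)\geq1/L$ for some $j\leq L$.

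\begin{lemma}[Limits in the Past]\label{lem-limit}
Let $\varphi$ be admissible. Along almost every path, $G\varphi(\xi_k)$ has a limit $[\varphi]$ as $k\to-\infty$, and
\[
\int[\varphi]\,dQ=\int\Theta_0\,\varphi(\xi_0)\,d\bQ .
\]
Moreover, for each $L$, $G\varphi(\xi_kg)\to[\varphi]$ uniformly over the $g$ that are $L$-accessible from $h_k$.
\end{lemma}

\begin{proof}
Let $\Phi=\sum_{k\in\mathbb Z}\Theta_k\varphi(\xi_k)$ and $\overline\Phi=\sum_{k\in\mathbb Z}|\varphi(\xi_k)|$. Unfolding the fundamental domain gives $\int\overline\Phi\,dQ=\int|\varphi(\xi_0)|\,d\bQ<\infty$, and likewise $\int\Phi\,dQ=\int\Theta_0\varphi(\xi_0)\,d\bQ$. By \eqref{eq-green},
\[
\int\overline\Phi^2dQ\leq2\int|\varphi(\xi_0)|\sum_{k\geq0}|\varphi(\xi_k)|\,d\bQ<\infty .
\]
Put $M_k=\sum_{j<k}\Theta_j\varphi(\xi_j)+\Theta_kG\varphi(\xi_k)$. For each $\ell$, the sequence $(M_{\tau_\ell+j})_{j\geq0}$ is the martingale of conditional expectations of $\Phi$. By the reverse martingale theorem, $M_{\tau_\ell}$ converges almost everywhere and in $L^2$ as $\ell\to-\infty$ through the integers. The limit $[\varphi]$ has the same integral as $\Phi$.

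By Doob's inequality and orthogonality of increments, the functions
\[
\max_{\tau_\ell\leq k\leq\tau_{\ell+1}}|M_k-M_{\tau_\ell}|^2\qquad(\ell\in\mathbb Z)
\]
have summable integrals. So $M_k\to[\varphi]$ as $k\to-\infty$. Since $M_k-G\varphi(\xi_k)\to0$, this proves the first assertion.

Fix $j\le L$, and let $V_k$ be the expectation of $(M_{k+j}-M_k)^2$ given the path up to time $k$. By orthogonality again, $\int\sum_kV_k\,dQ\leq j\|\Phi\|_2^2$. So $V_k\to0$ as $k\to-\infty$. If $w_k$ is very negative and the next $j$ steps have product $g$, then
\[
M_{k+j}-M_k=G\varphi(\xi_kg)-G\varphi(\xi_k)+O(e^{w_k}).
\]
If this event has probability at least $1/L$, then the square of the left side is at most $LV_k+o(1)$. This proves the last assertion.
\end{proof}

\subsection{Sliding}\label{sec-sliding}
This is the only place where we use that $m$ has no atoms.

\begin{proposition}[Sliding]\label{prop-sliding}
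For every test function $f$, we have $[\varphi_f]=0$ almost everywhere.
\end{proposition}

\begin{proof}
Write $U=[f]$ and $U'=[\varphi_f]$. These are the limits in the past of $u$ and $Du$. Let $\mathcal X$ be the probability space of pairs $\omega=(h_0,\text{backward steps})$, with the product topology. Suppose the proposition fails. By Fubini's theorem we may fix $w_0$ and $\beta>0$ with two properties. First, the convergence in Lemma \ref{lem-limit} holds almost surely on $\mathcal X$, for $f$ and for $\varphi_f$. Second, $\mathcal A=\{|U'|>\beta\}\subset\mathcal X$ has probability $b>0$.

By \eqref{eq-J}, we may fix $J$ so that $J_T>J$ has probability at most $b/20$ for every finite stopping time $T$. Let $0<\delta\leq e^{w_0}/\Lambda$ and $\kappa>0$. We will choose them at the end.

\medskip
\noindent\textbf{Claim 1 (Separation).} \emph{Fix a unit covector $h$ with $a(h)>0$, and let $h'\neq h$ be a unit covector close enough to it. Couple the backward walks from $h$ and $h'$. With probability at least $1-b/5$ they agree up to a time $T$ at which the two states are $(h_*,\eta)$ and $(h_*+\psi,\eta')$, where $\|h_*\|=\|h_*+\psi\|=1$ and}
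\begin{equation}\label{eq-sep}
\frac{\delta}{J}\leq e^{w_0}\frac{\|\psi\|}{\|\eta\|}\leq\Lambda\delta,\qquad\|\eta'-\eta\|\leq\kappa\|\eta\|.
\end{equation}
\emph{By taking $h'$ closer to $h$, we may also require $T$ to be as large and $\|\psi\|$ as small as we like.}

\begin{proof}[Proof of Claim 1]
Along the backward walk from $h$, put $d_k=\|h'\cdot\bg_k-h\cdot\bg_k\|$ and $\lambda_k=\|h'\bg_k\|/\|h\bg_k\|$. Then $|\log(\lambda_{k+1}/\lambda_k)|\leq Cd_k$. Let $T$ be the first $k$ with $d_kE_k\geq\delta$. Since $d_kE_k$ grows by at most the factor $\Lambda$ in each step, $T\to\infty$ uniformly as $h'\to h$, and $d_TE_T\leq\Lambda\delta$.

We check that $T$ is almost surely finite. If $T=\infty$, then $\sum d_k\leq\delta\sum E_k^{-1}<\infty$, so $\lambda_k$ has a positive limit. The covectors $\psi_k=h'/\lambda_k-h$ then converge to some $\psi_\infty\neq0$, and
\[
\|\psi_k\bg_k\|\|\bg_k^{-1}\|=d_kE_k\leq\delta.
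\]
By \eqref{eq-J} and Fatou's lemma, $J_k$ is almost surely bounded along a subsequence. Lemma \ref{lem-growth}(3) now shows that $\psi_\infty$ is proportional to $\eta_y$. So $\eta_y$ lies in the span of $h$ and $h'$. The dual domain is strictly convex, so this allows at most two points $y$. By Lemma \ref{lem-escape}(4), this event has probability zero.

For $k\leq T$ we have $d_k\leq\min(\Lambda^kd_0,\Lambda\delta/E_k)$, and $\sum_k\EE_h[E_k^{-1}]<\infty$ by Lemma \ref{lem-escape}(1). By dominated convergence,
\[
\EE_h\sum_{k\leq T}d_k\to0\qquad\text{as }h'\to h.
\]
So $d_T\to0$ and $\lambda_T\to1$ in probability. Also, for any fixed $N$, the two walks agree for $T+N$ steps with probability tending to $1$.

Let $y,y'$ be the two exit points, and put $\hat\eta=\eta_y\cdot\bg_T$ and $\hat\eta'=\eta_{y'}\cdot\bg_T$. Apply \eqref{eq-exit} to the walks restarted at time $T$. For $N$ large, outside an event of probability $b/10+o(1)$, we have $J_T\leq J$ and $\|\hat\eta'-\hat\eta\|\leq Ce^{-cN}$. Since $\|\hat\eta\bg_T^{-1}\|=\|\bg_T^{-1}\|/J_T$, it follows that
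\[
\frac{\|\eta_y\bg_T\|}{\|\eta_{y'}\bg_T\|}=\frac{\|\hat\eta'\bg_T^{-1}\|}{\|\hat\eta\bg_T^{-1}\|}=1+O(Je^{-cN}).
\]
Scale each of the two states at time $-T$ so that its first entry has norm one. The last three estimates, on $\lambda_T$, on directions and on norms, give the second inequality in \eqref{eq-sep} once $N$ is large and $h'$ is close to $h$. The first holds because $\|\psi\|=d_T$ and $\|\eta\|=e^{w_0}J_T/E_T$.
\end{proof}

\noindent\textbf{Claim 2 (Alignment).} \emph{There is $c_0>0$ independent of $\delta$ and $\kappa$, and there is $L$ depending on $\kappa$, with the following property. Let $\xi$ and $\xi'$ be states as in Claim 1, with $\|\psi\|$ small enough. Then there are $g\in\Gamma$, $L$-accessible from both, and $t\in\R$ such that}
\[
c_0\frac{\|\psi\|}{\|\eta\|}\leq|t|\leq\frac{1}{c_0}\frac{\|\psi\|}{\|\eta\|},\qquad|u(\xi'g)-u(v_t\xi g)|\leq C\kappa^c .
\]

\begin{proof}[Proof of Claim 2]
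The covector $\psi$ is nearly orthogonal to $h_*$, so it does not vanish on $\ker h_*$. The sphere $\partial\Omega\cap\ker h_*$ spans $\ker h_*$ and has no isolated points, and $\eta$ vanishes at no more than one of its points. So there is a point $x$ of this sphere with
\[
|\psi(\hat x)|\geq c_0\|\psi\|,\qquad\eta(\hat x)\geq c_0\|\eta\|.
\]
The constant $c_0$ can be taken uniform by compactness. Put $t=\psi(\hat x)/\eta(\hat x)$.

Let $g$ be the $j$-th element of a guided path to $x$. By Theorem \ref{thm-benoist}(2) and \eqref{eq-norm}, $g/\|g\|$ is within $o(1)$ of a map $\hat x\otimes v$ with $\|v\|=1$, uniformly as $j\to\infty$. Note that $\|\psi\|\le\|\eta\|$ and that $\psi-t\eta$ vanishes at $x$. So for $j$ large in terms of $\kappa$,
\[
\|\eta g\|\geq\tfrac12c_0\|\eta\|\|g\|,\qquad\|\psi g-t\eta g\|\leq\kappa\|\eta g\|.
\]
It follows that $\|\eta'g-\eta g\|\leq C\kappa\|\eta g\|$. Take $L=(\#S)^j$. If $\|\psi\|$ is small, then so is $\|\eta\|$ by \eqref{eq-sep}. In that case $g$ is $L$-accessible from both states, and $v_t\xi g$ has $a>0$ and negative level. Apply Lemma \ref{lem-potential}(3) to $v_t\xi g$ and $\xi'g$.
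\end{proof}

We now choose the constants. The number $t$ of Claim 2 satisfies $t_0\leq|t|\leq t_1$, where
\[
t_0=c_0\delta e^{-w_0}/J,\qquad t_1=\Lambda\delta e^{-w_0}/c_0.
\]
Choose $\delta$ so that $C_ut_1\leq\beta/4$, and put $\varepsilon=\min(\beta/4,\beta t_0/10)$. Choose $\kappa$ so that the error $C\kappa^c$ in Claim 2 is at most $\varepsilon$. This fixes $L$.

By the theorems of Lusin and Egorov, there is a compact set $K\subset\mathcal X$ whose complement has probability less than $b^2/16$, on which $U$ is continuous and the convergence in Lemma \ref{lem-limit} is uniform for this $L$, for both $f$ and $\varphi_f$. The set of $h$ with $\PP_h(\mathcal A)\geq b/2$ has $\pi$-measure at least $b/2$. The set of $h$ with $\PP_h(\mathcal X-K)>b/8$ has $\pi$-measure less than $b/2$. So the set of $h$ with
\[
\PP_h(\mathcal A)\geq b/2\qquad\text{and}\qquad\PP_h(\mathcal X-K)\leq b/8
\]
has positive measure. Since $\pi$ has no atoms, it contains a point $h$ and other points $h'$ arbitrarily close to $h$.

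For the coupled backward walks $\omega,\omega'$ from $h,h'$, the event that $\omega\in\mathcal A\cap K$ and $\omega'\in K$ has probability at least $b/4$. So it meets the event of Claim 1. Take such a pair, with $h'$ very close to $h$. Then $T$ is very large and $\omega'$ is very close to $\omega$, so $|U(\omega)-U(\omega')|\leq\varepsilon$. Let $\zeta=\xi g$ and $\zeta'=\xi'g$ be given by Claim 2. By uniform convergence on $K$, the three numbers
\[
|u(\zeta)-U(\omega)|,\qquad|u(\zeta')-U(\omega')|,\qquad|Du(\zeta)-U'(\omega)|
\]
are at most $\varepsilon$. Together with Claim 2, this gives $|u(v_t\zeta)-u(\zeta)|\leq4\varepsilon\leq\frac25\beta t_0$. But Lemma \ref{lem-potential}(2) gives
\[
|u(v_t\zeta)-u(\zeta)|\geq|t|\,(\beta-\varepsilon-C_ut_1)\geq\tfrac12\beta t_0,
\]
a contradiction.
\end{proof}

\subsection{Continuity}\label{sec-density}
We turn Proposition \ref{prop-sliding} into regularity of $m$ with the following lemma, which is proved in the appendix.

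\begin{lemma}[Density Criterion]\label{lem-density}
Let $\mu$ be a positive Radon measure on a connected open set $O\subset\R^n$. Let $X_1,\dots,X_n$ be H\"older vector fields on $O$ that form a basis at each point. Suppose that
\[
\Big|\int dF(X_i)\,d\mu\Big|\leq C\int|F|\,d\mu\qquad\text{for all }F\in C_c^\infty(O)\text{ and all }i.
\]
Then $\mu$ is zero or has a continuous positive density.
\end{lemma}

\begin{proposition}[Upgrade to Continuity]\label{prop-density}
The measure $m$ has a continuous positive density on $\cH$.
\end{proposition}

\begin{proof}
Fix a unit covector $h_*$ whose kernel meets $B(r_0)$, and a small neighborhood $O$ of $h_*$ on which $a=1$. Let $\chi\geq0$ be supported in $(-\infty,-A]$, with $\int\chi(w)e^w\,dw=1$. Here $A>0$ will be chosen below. Let $f$ be as in \eqref{eq-test}, with $F$ supported in $O$. Constants may now depend on $\chi$ and $z$, but not on $F$. Proposition \ref{prop-sliding} and Lemma \ref{lem-limit} give
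\begin{equation}\label{eq-parts}
\int\Theta_0\,Df(\xi_0)\,d\bQ=-\int\Theta_0\,(D\sP)u(\xi_0)\,d\bQ .
\end{equation}

\medskip\noindent\textbf{The right side.}
Since $q\geq0$, its derivative $Dq(\xi,s)$ vanishes when $a(hs)=0$. When $a(h)>0$ and $a(hs)>0$, we have $1\leq\#S\cdot p(h,s)/a(hs)$. Also $|u(\xi)|\leq\EE_\xi\sum_k|f(\xi_k)|$. Using shift invariance, the right side of \eqref{eq-parts} is therefore bounded in absolute value by
\[
C\int\frac{e^{w_0}\mathbf 1_{w_0\leq1}}{a(h_1)}\sum_{k\geq1}|f(\xi_k)|\,d\bQ
\ \leq\ C\int|f(\xi_0)|\sum_{k\geq0}\frac{\min(1,e^{w_{-k}-w_0})}{a(h_{-k})}\,d\bQ .
\]
The last inequality uses that $w_0$ is bounded where $f(\xi_0)\ne0$. There the term with $k=0$ equals $1$. For $k\geq1$ we have $\EE[1/a(h_{-k})\mid\mathcal F_{k-1}]\leq\#S$. So by \eqref{eq-back}, the $k$-th term has expectation at most $C\,\EE_{h_0}[e^{-c|\bg_{k-1}|}]$. By Lemma \ref{lem-escape}(1), these expectations have a bounded sum. So the right side is $O(\int|F|\,dm)$.

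\medskip\noindent\textbf{The left side.}
The term of $Df$ in which $\chi$ is differentiated also contributes $O(\int|F|\,dm)$. The other term contributes $\int dF(X_z)\,dm$, where
\[
X_z(h)=Z(h)\,\EE_h\big[Y\,\eta_y(z)\,\eta_y\big],\qquad Y=\int\chi(w)e^w\prod_{k\geq1}\theta(w+w_{-k}-w_0)\,dw .
\]
Here $X_z(h)$ is taken modulo $h$, so it is a tangent vector to the sphere. The differences $w_{-k}-w_0$ do not depend on $w_0$. We conclude that $|\int dF(X_z)\,dm|\leq C\int|F|\,dm$.

\medskip\noindent\textbf{The fields are H\"older.}
Let $\varrho=\|h-h'\|$ be small, and let $N$ be the largest integer with $\Lambda^N\leq\varrho^{-1/2}$. Outside an event of probability $C\varrho^{1/2}+Ce^{-cN}$, the backward walks from $h$ and $h'$ agree for $N$ steps and \eqref{eq-exit} holds. Let $N'$ be a small fixed fraction of $N$. For $k\leq N'$, the two values of $w_{-k}-w_0$ then differ by at most $C\Lambda^k(\varrho+e^{-cN})$, which is exponentially small in $N$. By \eqref{eq-back}, outside an event of probability $Ce^{-cN'}$ both values are negative for all $k>N'$, so those factors of $Y$ equal $1$. Hence $\|X_z(h)-X_z(h')\|$ is bounded by a constant times a positive power of $\varrho$.

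\medskip\noindent\textbf{The fields span.}
The tangent space at $h_*$ is dual to $\ker h_*$. For $z\in\ker h_*$, the pairing of $X_z(h_*)$ with $z$ is $Z(h_*)\,\EE_{h_*}[Y\eta_y(z)^2]$. The supporting hyperplanes of $\Omega\cap\ker h_*$ in $\ker h_*$ have no common point. So by Lemma \ref{lem-escape}(4), the form $\EE_{h_*}[\eta_y(z)^2]$ is positive definite on $\ker h_*$. Now $0\leq Y\leq1$, and by \eqref{eq-back} the probability that $Y=1$ tends to $1$ as $A\to\infty$. So for large $A$ the form with the factor $Y$ is positive definite too. As $z$ runs over a basis of $\ker h_*$, the fields $X_z$ thus form a basis at $h_*$, and so on a neighborhood of it.

\medskip
By Lemma \ref{lem-density}, near $h_*$ the measure $m$ is zero or has a continuous positive density. Every hyperplane in $\cH$ has a translate that meets $B(r_0)$, so the same alternative holds near every point of $\cH$. Finally, $\cH$ is connected and $m\neq0$.
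\end{proof}

\subsection{Eigenvalues and Limit Cones}\label{sec-cone}

\begin{proposition}[Zariski Density Fails]\label{prop-ellipsoid}
The domain $\Omega$ is an ellipsoid.
\end{proposition}

\begin{proof}
Let $\rho$ be the density of $m$ with respect to spherical volume. The map $h\mapsto h\cdot g$ has Jacobian $\|hg\|^{-(n+1)}$ at a unit covector $h$. Since $m$ is invariant and $\rho$ is continuous,
\[
\rho(h\cdot g)=\|hg\|^{n+1}\rho(h)
\]
for every $g\in\Gamma$ and every unit $h$ whose kernel meets $\Omega$. As $\rho$ is even and positive, an eigenvalue of $g$ with such an eigencovector has modulus $1$.

Suppose that $\ell_1(g)>\dots>\ell_{n+1}(g)$. Let $e_1,\dots,e_{n+1}$ be the corresponding eigenvectors. The attracting and repelling points $[e_1]$ and $[e_{n+1}]$ lie in $\partial\Omega$, and by strict convexity the open segment between them lies in $\Omega$. The dual basis covectors $e_2^*,\dots,e_n^*$ vanish on this segment. So $\ell_2(g)=\dots=\ell_n(g)=0$, which is impossible because $n\geq3$.

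Thus every $g\in\Gamma$ satisfies the homogeneous equation $\prod_i(\ell_i-\ell_{i+1})=0$. By Theorem \ref{thm-cone}, $\Gamma\cap{\rm SL}(V)$ is not Zariski dense. Theorem \ref{thm-benoist}(3) finishes the proof.
\end{proof}

\subsection{Deduction of Results}\label{sec-deduction}

\begin{proof}[Proof of Theorem \ref{thm-classification}]
The positive and negative parts of an invariant measure are invariant, and so are their atomic and nonatomic parts. An atom of an invariant Radon measure has a locally finite orbit, so it is closed by Lemma \ref{lem-atoms}. This describes the atomic part.

If a nonatomic part is nonzero, then $\Omega$ is an ellipsoid by Proposition \ref{prop-ellipsoid}. By Proposition \ref{prop-density}, that part is $m_0$ times a $\Gamma$-invariant continuous function. The stabilizer of a hyperplane in ${\rm PO}(n,1)$ is not compact, so the function is constant by Moore's ergodicity theorem \cite{Moo}.
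\end{proof}

For Theorem \ref{thm-crofton} we need one more well-known fact, whose proof is recalled in the appendix.

\begin{lemma}[Uniqueness]\label{lem-unique}
A metric on $\Omega$ has at most one Crofton measure.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm-crofton}]
If $\Omega$ is an ellipsoid, then a multiple of $m_0$ is a Crofton measure for the Hilbert metric, by the classical Crofton formula of hyperbolic space. So (1) implies (2) and (4). Clearly (2) implies (3), and (4) implies (1) by Theorem \ref{thm-classification}.

Suppose $m$ is a Crofton measure for an invariant metric $d'$. By Lemma \ref{lem-unique}, $m$ is invariant, so it has the form given in Theorem \ref{thm-classification}. Let $H$ be an atom, and choose $p\in H\cap\Omega$ on none of the countably many other atoms. The hyperplanes through $p$ form a null set for $m_0$, so $m(\{H\})=d'(p,p)=0$. Thus $m$ has no atoms. Since $m\neq0$, the domain is an ellipsoid and $m$ is a multiple of $m_0$. This proves that (3) implies (1), and it proves the last assertion.
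\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-exterior}]
The points of $\RP^n-\overline\Omega$ are the hyperplanes that meet the dual domain. That domain is strictly convex, is divided by $\Gamma$, and is not an ellipsoid. Apply Theorem \ref{thm-classification} to it.
\end{proof}

\appendix
\section{Proofs of Three Auxiliary Facts}

\begin{proof}[Proof of Lemma \ref{lem-escape} (Escape)]
Write $H=\Omega\cap\ker h$. The walk is the random walk on the network with vertices $\{g:a(hg)>0\}$ and conductance $a(hg)a(hgs)$ between $g$ and $gs$. The weight of the vertex $g$ is $a(hg)Z(hg)$. Call $g$ a \emph{core} vertex if $a(hg)=1$. Every vertex has a core neighbor. By following a segment in $H$ as for guided paths, any two core vertices at distance at most $L\geq 1$ are joined by a core path with at most $CL$ edges.

\medskip
\noindent\textbf{Claim.} \emph{At least $c\,\#F$ core edges leave any finite set $F$ of core vertices.}

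For each $g\in F$ choose $x_g\in H$ within $r_0+2$ of $go$, and choose $x\in H$ different from these points. Given $R$ and $L$, call a core vertex $g'$ a \emph{child} of $g$ if $|d(go,g'o)-L|\leq R$ and the Gromov product of $x$ and $g'o$ at $go$ is at most $R$. Then $go$ is within a distance depending only on $R$ of the point of $[x,g'o]$ at distance $L$ from $g'o$. So a vertex is a child of at most $C(R)$ vertices, whatever $L$ is.

There is an $R$ such that, for any $N$ and all $L$ large in terms of $N$, every $g\in F$ has $N$ children. To see this, translate so that $g=e$, and work in a fixed affine chart containing $\overline\Omega$. Since $\dim H\geq2$, there is a $2$-plane in $H$ through $x$ and $x_g$. In it take $N$ equally spaced rays from $x_g$, all within angle $\pi/4$ of the direction opposite to $x$. Their endpoints are at Euclidean distance at least $c$ from $x$ and at least $c/N$ from each other. So their Gromov products with $x$ are bounded independently of $N$, and their mutual Gromov products are bounded in terms of $N$. For large $L$, core vertices near the points at distance $L$ on these rays are therefore distinct children.

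Take $N\geq2C(R)$. Then $F$ has at least $2\,\#F$ children, so at least $\#F$ of them lie outside $F$. Each is joined to $F$ by a core path of bounded length, which contains an edge leaving $F$. As degrees are bounded, the claim follows.

\medskip
Now let $F$ be any finite set of vertices. A non-core vertex of $F$ either has a core neighbor in $F$, or lies on an edge leaving $F$ whose conductance is comparable to its weight. With the claim, this shows that the weight of $F$ is at most $C$ times the conductance of the edges leaving it. By Cheeger's inequality \cite[\S6.2]{LP}, the transition operator has norm at most some $\lambda<1$ on the weighted $\ell^2$ space, with $\lambda$ independent of $h$. The law of $g_1$ has density at most $1$ with respect to the weights and has at most $\#S$ atoms. Hence
\begin{equation}\label{eq-heat}
\PP_h(g_k=g)\leq C\lambda^k\qquad\text{for all }g\text{ and }k.
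\end{equation}
Part (1) follows, since balls in $\Gamma$ grow at most exponentially.

Outside an event of probability $Ce^{-cK}$, we have $|g_k|\geq ck$ for all $k\geq K$. Then $(g_ko|g_{k+1}o)\geq ck-C$ for these $k$. Summing in a visual metric gives
\begin{equation}\label{eq-cauchy}
(g_jo|g_ko)\geq cK-C\qquad\text{for all }j,k\geq K.
\end{equation}
This proves (2).

For (3), let $L$ be large and let $K$ be a large fixed multiple of $L$. Suppose that \eqref{eq-cauchy} holds and that $(z|g_ko)\geq L$ for some $k$. Then $(z|g_ko)\geq L-C$ for some $k\leq K$. So $[o,g_ko]$ passes within $C$ of the point $z'\in[o,z]$ at distance $L/2$ from $o$. The walk gives a path of length at most $CK$ with the same endpoints, so it passes within $C\log K$ of $z'$ \cite[III.H.1.6]{BH}. There are at most $CK^C$ elements $g$ with $go$ that close to $z'$. Each has $|g|\geq L/3$, so by \eqref{eq-heat} it is visited with probability at most $Ce^{-cL}$. This proves the first bound in (3), and the second follows on passing to the limit.

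By (3), the law of $y$ has no atoms. Given $x\in\partial\Omega\cap\ker h$, the walk follows a guided path toward $x$, up to any prescribed element $g$, with positive probability. Apply (3) to the walk from $hg$, with $z=g^{-1}o$. With conditional probability at least $1/2$ we get $(go|y)\geq|g|-C$. So $x$ is in the support, which proves (4).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-density} (Density Criterion)]
We use the monotonicity computation familiar from geometric measure theory. Let $\alpha\le1$ be a H\"older exponent, and let $x$ range over a compact subset of $O$. After taking constant linear combinations, which depend on $x$ and have bounded coefficients, we may assume that $X_j(z)=e_j+O(|z-x|^\alpha)$.

Let $k:[0,\infty)\to[0,\infty)$ be smooth and nonincreasing, constant near $0$, and positive exactly on $[0,1)$, with $\int_{\R^n}k(|z|)\,dz=1$. For small $r$ put $I(r)=\int k(|z-x|/r)\,d\mu(z)$. Then
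\[
rI'(r)=\int\frac{|z-x|}{r}\,\big|k'(|z-x|/r)\big|\,d\mu(z).
\]
Apply the hypothesis to $X_j$ and $F_j(z)=(z_j-x_j)\,k(|z-x|/r)$, and sum over $j$. This gives
\[
|nI-rI'|\leq Cr^\alpha(I+rI')+CrI.
\]
For small $r$ it follows that $|nI-rI'|\leq Cr^\alpha I$. So $\rho_r(x)=r^{-n}I(r)$ satisfies $|\partial_r\rho_r|\leq Cr^{\alpha-1}\rho_r$. Hence $\rho_r$ has a limit $\rho$ as $r\to0$, and
\[
e^{-Cr^\alpha}\rho_r\leq\rho\leq e^{Cr^\alpha}\rho_r .
\]
The convergence is locally uniform, so $\rho$ is continuous. Since $\rho_r\,dx\to\mu$ weakly, $\rho$ is the density of $\mu$. If $\rho(x)=0$ then $I(r)=0$, so $\mu$ vanishes near $x$. The zero set of $\rho$ is therefore open and closed.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-unique} (Uniqueness)]
Let $m$ be the difference of two Crofton measures, and let $\Omega'$ be a convex domain with compact closure in $\Omega$. Average the translates of $m$ against a smooth bump function supported near the identity of ${\rm PGL}(V)$. On the hyperplanes meeting $\Omega'$, the result has a smooth density $\rho$. It still gives mass zero to the hyperplanes meeting any segment in $\Omega'$.

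In an affine chart, write hyperplanes as $\{\langle\nu,\cdot\rangle=t\}$ with $\|\nu\|=1$. Shrinking a segment of direction $v$ to a point $p\in\Omega'$ gives
\[
\int_{S^{n-1}}|\langle\nu,v\rangle|\,\rho(\nu,\langle\nu,p\rangle)\,d\nu=0\qquad\text{for all }v .
\]
The cosine transform is injective on even functions \cite[\S3.5]{Sch}, so $\rho$ vanishes on the hyperplanes through $p$. Letting the bump function concentrate and $\Omega'$ exhaust $\Omega$ shows that $m=0$.
\end{proof}

\end{document}
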